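\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\CC}{{\mathbb C}}\nc{\PP}{{\mathbb P}}\nc{\ZZ}{{\mathbb Z}}
\nc{\QQ}{{\mathbb Q}}\nc{\BA}{{\mathbb A}}\nc{\BN}{{\mathbb N}}
\nc{\KK}{{\mathbb K}}
\nc{\bG}{{\mathbf G}}\nc{\bB}{{\mathbf B}}\nc{\bP}{{\mathbf P}}
\nc{\bN}{{\mathbf N}}\nc{\bH}{{\mathbf H}}\nc{\bX}{{\mathbf X}}
\nc{\bL}{{\mathbf L}}
\nc{\CA}{{\mathcal A}}\nc{\CB}{{\mathcal B}}\nc{\cD}{{\mathcal D}}
\nc{\CF}{{\mathcal F}}\nc{\CG}{{\mathcal G}}\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}\nc{\CS}{{\mathcal S}}\nc{\CV}{{\mathcal V}}
\nc{\CY}{{\mathcal Y}}\nc{\CI}{{\mathcal I}}
\nc{\fa}{{\mathfrak a}}\nc{\fc}{{\mathfrak c}}\nc{\fn}{{\mathfrak n}}
\nc{\fr}{{\mathfrak r}}\nc{\fp}{{\mathfrak p}}\nc{\fP}{{\mathfrak P}}
\nc{\al}{\alpha}\nc{\cal}{\check\alpha}
\nc{\gr}{\operatorname{gr}}\nc{\ad}{\operatorname{ad}}
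\nc{\Ad}{\operatorname{Ad}}\nc{\ord}{\operatorname{ord}}
\nc{\Prim}{\operatorname{Prim}}

\begin{document}

\title[Quantization of the space of $G$-monopoles]
{Quantization and the orbit method\\ for the space of $G$-monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bP$ be a parabolic subgroup of a complex semisimple group $\bG$.
Finkelberg, Kuznetsov, Markarian and Mirkovi\'c constructed a Poisson structure
on the space of based maps $\PP^1\to\bG/\bP$ of degree $\beta$ and found its
symplectic leaves. We prove a quantum version of both results, for all $\bG$,
$\bP$ and $\beta$. The Poisson structure extends to the affine variety $Z$ of
based quasimaps, and it is the classical limit of an explicit algebra $\CY$ of
difference operators with $\gr\CY=\CC[Z]$. We find the leaves of $Z$ and their
closures, and we show that the space of leaves is homeomorphic to the space of
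primitive ideals of $\CY$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $\bG$ be a simply connected complex semisimple group with simple coroots
$\al_i$ and simple roots $\cal_i$, $i\in I$. A subset $J\subset I$ determines a
parabolic subgroup $\bP_J\supset\bB$ and a flag variety $\bX_J=\bG/\bP_J$. Fix
$\beta=\sum_{i\notin J}b_i\al_i\in\BN[I-J]$. The based maps
$(\PP^1,\infty)\to(\bX_J,\bP_J)$ of degree $\beta$ form a smooth variety $\CM$.
It is open in the affine variety $Z$ of based quasimaps, the parabolic zastava
space. For $J=\emptyset$ and degree $\al$ we write $\bX$, $\CM^\al$, $Z^\al$.

The two theorems of \cite{FKMM} say that $\CM$ has a natural Poisson structure,
and that its leaves are the $\bP_J$-translates of the images of certain
monopole spaces $\CM^\al$. The purpose of this note is to quantize both
theorems.

\subsection{}\label{intro}
The quantization is given by simple formulas. Put $c_{ij}=(\cal_i,\cal_j)$ and
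$d_i=c_{ii}/2$, the short roots having square length $2$. For
$\al=\sum a_i\al_i\in\BN[I]$ take a colored set $\Sigma=\bigsqcup_i\Sigma_i$
with $|\Sigma_i|=a_i$. For $s\in\Sigma_i$ and $t\in\Sigma_j$ write $d_s=d_i$ and
$c_{st}=c_{ij}$. Consider generators $x_s,Y_s$ $(s\in\Sigma)$ with relations
\begin{equation}\label{rel}
\begin{gathered}
{}[x_s,x_t]=0,\qquad [x_s,Y_t]=\delta_{st}d_sY_t,\\
Y_sY_t=\frac{x_s-x_t+c_{st}/2}{x_s-x_t-c_{st}/2}\,Y_tY_s\qquad(s\ne t),
\end{gathered}
\end{equation}
and put
$$
e_i=-\frac1{d_i}\sum_{s\in\Sigma_i}Y_s,\qquad
A_i(z)=\prod_{s\in\Sigma_i}(z-x_s).
$$
Take $a_i=b_i$ for $i\notin J$, and $a_j$ large for $j\in J$. Let $\CY$ be
generated by the coefficients of all the commutators
$$
[e_{k_1},[e_{k_2},\dots[e_{k_n},A_i(z)]\dots]],\qquad
i\notin J,\quad n\ge0,\quad k_1,\dots,k_n\in I.
$$
We prove that $\CY$ does not depend on the $a_j$, that $\bP_J$ acts on it, and
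that $\gr\CY=\CC[Z]$. The resulting Poisson structure on $Z$ extends that of
\cite{FKMM}. This is Theorem~\ref{quant}.

\subsection{}
The leaves of $Z$ are described in Theorem~\ref{leaves}. Their closures are
normal, and the closure order is expressed through rational curves in
$\bP_J/\bB$. To each leaf we attach an explicit ideal of $\CY$, the quotient by
which quantizes the closure of the leaf. Theorem~\ref{prim} says that this is a
\emph{homeomorphism from the space of leaves onto the primitive spectrum of
$\CY$}, and that all prime ideals of $\CY$ are completely prime.

For example, let $\bX_J=\PP^n$ and let the degree be one. Then $\CY$ is the
enveloping algebra of the solvable Lie algebra with basis $x,y_1,\dots,y_n$ and
relations $[x,y_k]=y_k$, $[y_k,y_l]=0$. The leaves are the coadjoint orbits.
Thus Theorem~\ref{prim} is an analogue of Mathieu's theorem on the Dixmier map
\cite{Ma}. See \cite{Go} for similar expectations about other quantizations.

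\subsection{}
The earlier quantizations concern $J=\emptyset$. The operators of \S\ref{intro}
are, up to normalization, those of Gerasimov, Kharchev, Lebedev and Oblezin
\cite{GKLO}, who quantized an open part of $\CM^\al$. Elliptic relations of the
shape \eqref{rel} go back to Feigin and Odesskii \cite{FO}. The variety $Z^\al$
was quantized in types $A$ and $C$ in \cite{FR1,FR2}, conditionally in all types
in \cite{KWWY}, and by Coulomb branch methods in \cite{BFN}; see \cite{NW} for
the non simply laced Coulomb branches. Muthiah and Weekes \cite{MW} quantize the
maps which add defect, for arbitrary quivers. Hence we claim no novelty for
Theorem~\ref{quant} when $J=\emptyset$. We know of no earlier version of it for
general $\bG$ and $J$, and of no earlier version of Theorem~\ref{prim}.

The main step is to describe our algebras by valuations inside a simple
algebra. The valuations resemble the slope conditions for shuffle algebras
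\cite{Ne}, and the description rests on a theorem of Kato \cite{Ka}, recalled in
\S\ref{kato}. The proof of simplicity uses an argument from the theory of Galois
orders \cite{FuO} and the mechanism of Sklyanin's separation of variables.
Lemma~\ref{bimod} is a variant of arguments of Martindale and of Robson and
Small, cf.\ \cite[Chapter 10]{MR}.

\subsection{Notations}
We write $\bB=\bH\bN$, and $\bN_-$ for the opposite unipotent group. The
Chevalley generators are $E_i,F_i,H_i$. Let $V_i$ be the fundamental module of
highest weight $\check\omega_i$, with highest vector $v_i$ and dual lowest
vector $v_i^*\in V_i^*$. The projection $\varpi:\bX\to\bX_J$ induces
$\varpi_*:\BN[I]\to\BN[I-J]$. We call $\al$ a \emph{lift} of $\varpi_*\al$, and
put $\al_J=\al-\varpi_*\al$ and $|\al|=\sum a_i$. The space of collections
$D=(D_i)$ of monic polynomials of multidegree $\gamma$ is denoted by
$\BA^\gamma$.

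A point of $Z$ is a collection of polynomials $\phi_i\in V_i[z]$, $i\notin J$,
with leading terms $z^{b_i}v_i$, such that for general $z$ the lines
$\CC\phi_i(z)$ define a point of $\bX_J$. We give $Z$ the reduced structure.
Each point is uniquely of the form $(D_i\psi_i)$, where $\psi$ is a based map
and the $D_i$ are monic; $D$ is called the defect. The algebra $\CC[Z]$ is
graded, the coefficients of $z^{b_i-r}$ in $\phi_i$ having degree $r$. An
element $g\in\bP_J$ acts by $g*\phi_i=\check\omega_i(g)^{-1}g\phi_i$.

\section{The algebra $\CY$}

\subsection{}
Let $R$ be the ring obtained from $\CC[x_s:s\in\Sigma]$ by inverting all
$x_s-x_t+c$ with $s\ne t$ and $c\in\frac12\ZZ$. Let $\cD=\cD^\al$ be generated
by $R$ and the $Y_s^{\pm1}$, subject to \eqref{rel}. Conjugation by $Y_s$
replaces $x_s$ with $x_s-d_s$. The fraction in \eqref{rel} commutes with $Y_r$
for $r\ne s,t$, so $\cD$ is an iterated skew Laurent extension of $R$. Thus it
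is a domain, and the ordered monomials $Y^m$, $m\in\ZZ^\Sigma$, form an
$R$-basis.

The group $W=\prod S_{a_i}$ of color preserving permutations acts on $\cD$. The
coefficients of the $A_i$ generate $\Gamma=\CC[x]^W$. We put
$\partial_i=\ad e_i$.

\subsection{}
For $s\in\Sigma_i$ put $A_s(z)=A_i(z)/(z-x_s)$. For $j\ne i$ put
$m_{ij}=-c_{ij}/d_j=-\langle\al_j,\cal_i\rangle$. Define
\begin{gather*}
P_{ij}(z)=\prod_{k=0}^{m_{ij}-1}A_j(z+c_{ij}/2+kd_j),\qquad
P_i=\prod_{j\ne i}P_{ij},\\
\Theta_i(z)=\frac{P_i(z)}{A_i(z)A_i(z-d_i)},\qquad
\theta_s(z)=\frac{P_i(z)}{A_s(z)A_s(z-d_i)},\\
\bar Y_s=Y_s^{-1}\theta_s(x_s),\qquad
\bar Y_i^{(r)}=\sum_{s\in\Sigma_i}\bar Y_sx_s^r\quad(r\ge0),\\
B_i(z)=\sum_{s\in\Sigma_i}Y_sA_s(z),\qquad
C_i(z)=\sum_{s\in\Sigma_i}\bar Y_sA_s(z).
\end{gather*}
The following identities are of the kind found in \cite{GKLO}.

\begin{lem}\label{ident}
$1)$ $\partial_iA_j=-\delta_{ij}B_i$ and $\partial_iB_i=0$.

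$2)$ $\partial_j^{m_{ij}+1}e_i=0$ for $j\ne i$.

$3)$ $\partial_j\bar Y_i^{(r)}$ is $\delta_{ij}$ times the coefficient of
$z^{-r-1}$ in the expansion of $\Theta_i$ at infinity. In particular it lies in
$\Gamma$.
\end{lem}

\begin{proof}
1) The first formula holds because $[Y_s,A_i]=d_iY_sA_s$ for $s\in\Sigma_i$. In
$[\sum_tY_t,B_i]$ the terms with $t=s$ vanish. A pair $s\ne t$ contributes a
multiple of
$$
[Y_t,(z-x_t)Y_s]+[Y_s,(z-x_s)Y_t]=(x_s-x_t+d_i)Y_tY_s-(x_s-x_t-d_i)Y_sY_t,
$$
which is zero by \eqref{rel}.

2) Let $s\in\Sigma_i$ and $t\in\Sigma_j$. Conjugation by $Y_t$ multiplies both
$Y_s$ and $P_{ij}(x_s)$ on the left by
$(x_s-x_t-c_{ij}/2)/(x_s-x_t+c_{ij}/2)$. So $\partial_j$ kills
$P_{ij}(x_s)^{-1}Y_s$. Each of the $m_{ij}$ factors of $P_{ij}(x_s)$ is killed by
$\partial_j^2$. By the Leibniz rule $\partial_j^{m_{ij}+1}Y_s=0$.

3) For $t\in\Sigma_i-\{s\}$, conjugation by $Y_t$ multiplies both $Y_s$ and
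$\theta_s(x_s)$ by $(x_s-x_t-d_i)/(x_s-x_t+d_i)$. Together with the computation
in 2), this shows that $\bar Y_s$ commutes with all $Y_t$, $t\ne s$. Also
$Y_s\bar Y_s=\theta_s(x_s)$ and $\bar Y_sY_s=\theta_s(x_s+d_i)$. Therefore
$$
\partial_i\bar Y_i^{(r)}=\frac1{d_i}\sum_{s\in\Sigma_i}
\bigl(\theta_s(x_s+d_i)(x_s+d_i)^r-\theta_s(x_s)x_s^r\bigr).
$$
This is the sum of the finite residues of $z^r\Theta_i(z)$.
\end{proof}

By part 2), $E_k\mapsto\partial_k$ is an action of $\fn$ on $\cD$. The
$\fn$-module $V_i^*$ is generated by $v_i^*$ with defining relations
$E_k^{1+\delta_{ik}}v_i^*=0$. By part 1) there is therefore a unique
$\Phi_i=\Phi_i^\al\in\cD\otimes V_i[z]$ such that
\begin{equation}\label{Phi}
v_i^*(\Phi_i)=A_i,\qquad \partial_k\Phi_i=-E_k\Phi_i\quad(k\in I).
\end{equation}
Its leading term is $z^{a_i}v_i$, and its components span the commutators of
\S\ref{intro}.

\subsection{}
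For $\al\in\BN[I]$ with $\varpi_*\al\le\beta$ put
$$
\Lambda_\al=\BA^{\beta-\varpi_*\al}\times\bP_J/\bB .
$$
We write the points of $\Lambda_\al$ as triples $p=(\al,D,g\bB)$. As in
\cite{FKMM}, we call $\al$, and also $p$, \emph{special} if
$\langle\al,\cal_j\rangle\le0$ for all $j\in J$. There are finitely many special
$\al$, since the inverse Cartan matrix of $J$ has nonnegative entries. Put
$$
J(\al)=\{j\in J:\langle\al,\cal_j\rangle=0\}.
$$

Let $\CF$ be the free associative algebra on the coefficients of universal
polynomials $\Psi_i=z^{b_i}v_i+\dots\in\CF\otimes V_i[z]$, $i\notin J$. It is
graded and acted on by $\bP_J$ in the same way as $\CC[Z]$. A triple $p$, with a
choice of $g$, gives a morphism and a homomorphism
\begin{align*}
\iota_p&:\CM^\al\to Z,&\phi&\mapsto(D_i\cdot g*\phi_i)_{i\notin J},\\
\rho_p&:\CF\to\cD^\al,&\Psi_i&\mapsto D_i\cdot g*\Phi^\al_i.
\end{align*}
Let $\CM_p$ be the image of $\iota_p$, let $Z_p$ be its closure, and let
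$K_p=\ker\rho_p$. The sets $\CM_p$ and $Z_p$ depend only on $p$. By the next
lemma so does $K_p$.

\begin{lem}\label{stab}
The ideal $K_p$ depends only on $\al$, $D$ and $g\bP_{J(\al)}$.
\end{lem}

\begin{proof}
We have to show that for $g=1$ the kernel is stable under $\bP_{J(\al)}$. It is
$\bN$-stable by \eqref{Phi}. It is $\bH$-stable because $\cD$ is graded by the
root lattice, with $Y_s$ of weight $\cal_i$ for $s\in\Sigma_i$. Put
$$
h_j=\sum_{t\in\Sigma}\frac{c_{jt}}{d_jd_t}\,x_t,\qquad f_j=\frac1{d_j}\bar Y_j^{(0)}.
$$
Then $[h_j,e_k]=\langle\al_j,\cal_k\rangle e_k$. If $j\in J(\al)$, then
$\Theta_j=1+d_j(h_j+{\rm const})z^{-1}+\cdots$, so that
$[e_k,f_j]=\delta_{jk}(h_j+{\rm const})$.

Let $j\in J$ and $i\notin J$. Then $h_j,f_j$ commute with $A_i$, while $H_j,F_j$
kill $v_i^*$. Since $v_i^*$ generates $V_i^*$ under the $E_k$, we obtain
\begin{equation}\label{hf}
[h_j,\Phi_i]=-H_j\Phi_i\quad(j\in J),\qquad
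[f_j,\Phi_i]=-F_j\Phi_i\quad(j\in J(\al)).
\end{equation}
So the kernel is stable under $F_j$ for $j\in J(\al)$.
\end{proof}

Clearly $K_{gp}=gK_p$. For fixed $a\in\CF$ the set
$\{p\in\Lambda_\al:a\in K_p\}$ is closed, because $\rho_p(a)$ is a regular
function of $D$ and $g$. For $T\subset\Lambda_\al$ put
$K_T=\bigcap_{p\in T}K_p$. We define
$$
\CY=\CF\big/\textstyle\bigcap_pK_p,
$$
where $p$ runs over all triples. This is a filtered algebra with an action of
$\bP_J$.

\begin{thm}\label{quant}
The assignment $\Psi_i\mapsto\phi_i$ induces a $\bP_J$-equivariant isomorphism
$\gr\CY\cong\CC[Z]$. The commutator in $\CY$ defines a Poisson structure on $Z$
whose restriction to $\CM$ is that of \cite[Theorem~1]{FKMM}. If $\al$ is a lift
of $\beta$ with all $a_j$, $j\in J$, large enough, then $\rho_{(\al,1,\bB)}$
embeds $\CY$ into $\cD^\al$. In particular $\CY$ is a Noetherian domain.
\end{thm}

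The proof is completed in \S\ref{proof1}.

\section{The case of $\bX$}

\subsection{The coordinates}
The variety $Z^\al$ is irreducible of dimension $2|\al|$ \cite{FM}. Identify
$\bN_-$ with the open cell of $\bX$. It has the additive characters
$\chi_i(n)=v_i^*(E_inv_i)$, which we view as rational functions on $\bX$. Let
$U\subset Z^\al$ be the open set where $\prod_iv_i^*(\phi_i)$ has simple roots.
For $\phi\in U$ write
$$
\chi_i(\phi(z))=\frac{v_i^*(E_i\phi_i(z))}{v_i^*(\phi_i(z))}
=\sum_{s\in\Sigma_i}\frac{\eta_s}{z-x_s},
$$
where the $x_s$ are the roots of the denominator. By the factorization property
(\cite{FM}, see also \cite[\S2]{BDF}), the functions $x_s,\eta_s$ identify $U$
with the quotient by $W$ of
$\{x_s\ne x_t\text{ for }s\ne t\}\subset\CC^\Sigma\times\CC^\Sigma$. The subset
$U\cap\CM^\al$ is given by $\prod\eta_s\ne0$.

Up to sign, the coordinate $y_s$ of \cite{FKMM} is $\eta_sA_s(x_s)$. Thus
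\cite[Proposition~2]{FKMM} takes the form
\begin{equation}\label{br}
\{x_s,x_t\}=0,\quad\{x_s,\eta_t\}=\delta_{st}d_s\eta_t,\quad
\{\eta_s,\eta_t\}=\frac{c_{st}\eta_s\eta_t}{x_s-x_t}\quad(s\ne t).
\end{equation}

Let $\tau_k$ be the vector field of the flow $\exp(\epsilon E_k)$, on $\bX$ or on
$\CM^\al$. For $n\in\bN_-$ we have $\Ad(n^{-1})E_k\in E_k+\chi_k(n)H_k+\fn_-$.
Hence
\begin{equation}\label{flow}
E_kn=\tau_k(n)+n\bigl(E_k+\chi_k(n)H_k\bigr).
\end{equation}

\begin{lem}\label{ham}
On $\CM^\al$ we have $\tau_k=\{d_k^{-1}\sum_{s\in\Sigma_k}\eta_s,\ \cdot\ \}$.
\end{lem}

\begin{proof}
By \eqref{flow}, $\tau_k\chi_j$ is the coefficient of $F_j$ in $\Ad(n^{-1})E_k$.
For $j=k$ it equals $-\chi_k^2$. Comparing the polar parts at $x_t$,
$t\in\Sigma_k$, we get
$$
\tau_kx_t=-\eta_t,\qquad
\tau_k\eta_t=\sum_{s\in\Sigma_k-\{t\}}\frac{2\eta_s\eta_t}{x_s-x_t}.
$$

Now let $t\in\Sigma_j$ with $j\ne k$. Then $\tau_kx_t=0$. The point $\phi(x_t)$
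lies over the open cell of $\bX_{\{j\}}$. So $\phi(z)=n_0(z)\exp(\chi_jF_j)$,
where $n_0(z)\in\ker\chi_j$ is regular at $x_t$. It follows that
$\tau_k\chi_j+(c_{jk}/d_k)\chi_k\chi_j$ is regular at $x_t$, whence
$$
\tau_k\eta_t=\frac{c_{jk}}{d_k}\sum_{s\in\Sigma_k}\frac{\eta_s\eta_t}{x_s-x_t}.
$$
These formulas agree with \eqref{br}.
\end{proof}

\subsection{}\label{degS}
Let $S\subset\Sigma$ be a subset of colored cardinality $\gamma\le\al$. On $R$
let $\deg_S$ be the degree in the variables $x_s$, $s\in S$. Put
$$
\deg_S\sum_mr_mY^m=\max_m\Bigl(\deg_Sr_m+\sum_{s\in S}m_s\Bigr).
$$
This defines a filtration of $\cD$. By \eqref{rel}, for $s\in S$ the symbols of
$x_s$ and $Y_s$ are central; we denote them by $x_s$ and $\eta_s$. We have
$$
\gr_S\cD^\al\subset\cD^{\al-\gamma}\otimes\CC(x_s,\eta_s:s\in S).
$$
Hence $-\deg_S$ is a valuation, and the $\partial_k$ do not increase $\deg_S$.

The words \emph{degree} and \emph{symbol}, with no mention of $S$, refer to
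$S=\Sigma$. In this case the associated graded ring is the commutative ring
$\CC[x_s,\eta_s^{\pm1},(x_s-x_t)^{-1}]$, and the commutator induces the bracket
\eqref{br}. So the symbol $\bar a$ of an element $a\in\cD^W$ is a function on
$U\cap\CM^\al$. By Lemma~\ref{ham}, $\partial_k$ induces $-\tau_k$. By
\eqref{Phi}, a coefficient of $z^{a_i-r}$ in $\Phi_i$ has degree at most $r$,
and its class in degree $r$ is the corresponding coefficient of $\phi_i$.

Consider the algebra
$$
\CA=\CA^\al=\{a\in\cD^W:\ \partial_k^na=0\text{ for all }k\in I\text{ and }n\gg0\}.
$$
By Lemma~\ref{ident} it contains $\Gamma$, the $e_i$ and the $\bar Y_i^{(r)}$.
So it contains the coefficients of $\Phi_i$ and $B_i$. It also contains those of
$C_i$, because $A_s(z)=(A_i(z)-A_i(x_s))/(z-x_s)$ is a polynomial in $x_s$ with
coefficients in $\Gamma[z]$ independent of $s$.

\begin{pr}\label{regular}
The symbol of any element of $\CA$ is regular on $\CM^\al$.
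\end{pr}

\begin{proof}
Let $\phi\in\CM^\al$. By Kleiman's theorem, for general $g\in\bG$ the map
$g\phi$ meets the union of the divisors $v_i^*=0$ only at its smooth points, and
transversally. These divisors are $\bN_-\bH$-stable, so we may take $g\in\bN$.
Thus every $\bN$-orbit in $\CM^\al$ meets $U$.

Suppose that $\bar a$ has a pole along a prime divisor of $\CM^\al$. This
divisor misses $U$, so it is not $\bN$-stable, and some $\tau_k$ is not tangent
to it. Each application of $\tau_k$ then raises the order of the pole. This
contradicts $\tau_k^n\bar a=0$.
\end{proof}

\subsection{}
The next statement is the quantum counterpart of the fact that $\CM^\al$ is
symplectic.

\begin{pr}\label{simple}
The algebra $\CA$ is simple.
\end{pr}

\begin{proof}
Let $\fa$ be a nonzero proper ideal. We show first that $\fa\cap\Gamma\ne0$.

Let $\KK=\CC(x)$, and let $\KK\CA$ be the left $\KK$-span of $\CA$ in the ring
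$\KK\otimes_R\cD$. It contains all $Y_s^{\pm1}$, as one sees by substituting
$z=x_s$ on the left in $B_i$ and $C_i$. If it contains $Y^m$, then it contains
$\KK Y^m\CA=Y^m\KK\CA$. Hence it is the whole ring. It follows that $\KK\fa$,
and therefore $\fa$, contains an element $a=\sum r_mY^m$ with $r_0\ne0$.

The algebra $\Gamma\otimes\Gamma$ acts on $\cD$ by left and right
multiplications. On $RY^m$ it acts through a homomorphism $\pi_m$ to $\CC[x]$.
The kernel of $\pi_m$ is the ideal of the image of the finite map
$$
\CC^\Sigma\to\BA^\al\times\BA^\al,\qquad
(x_s)\mapsto\bigl((x_s),(x_s-d_sm_s)\bigr).
$$
These images are irreducible of the same dimension, and only for $m=0$ is the
image the diagonal. So some element of $\Gamma\otimes\Gamma$ kills all the terms
of $a$ with $m\ne0$ and does not kill $r_0$. We get a nonzero element of
$\fa\cap R^W$. Clearing its denominator gives a nonzero element of
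$\fa\cap\Gamma$.

Next we need two identities:
\begin{gather}
(z-w)A_i(z)B_i(w)=(z-w-d_i)B_i(w)A_i(z)+d_iB_i(z)A_i(w),\label{AB}\\
C_i(z+d_i)B_i(z)\in P_i(z+d_i)+\CA[z]A_i(z).\label{CB}
\end{gather}
The first is checked on each summand of $B_i$, using $x_sY_s=Y_s(x_s+d_i)$. For
the second, write the left side as $\sum_{s,t}\bar Y_tA_t(z+d_i)Y_sA_s(z)$. A
term with $t\ne s$ lies in $\cD[z]A_i(z)$, since
$(z+d_i-x_s)Y_s=Y_s(z-x_s)$. The sum of the other terms lies in $R[z]$, and at
$z=x_s$ it equals $P_i(x_s+d_i)$. This proves \eqref{CB} with $\cD$ in place of
$\CA$. The quotient lies in $\CA[z]$ by uniqueness of division by the monic
polynomial $A_i$.

Let $\Bbbk$ be an algebraic closure of the residue field of a minimal prime of
$\Gamma/(\fa\cap\Gamma)$. The localization of the right $\Gamma$-module
$\CA/\fa$ at this prime is a nonzero module over an Artinian local ring. Hence
$M=(\CA/\fa)\otimes_\Gamma\Bbbk\ne0$. Call $u\in\Bbbk^\Sigma$ a \emph{weight} if
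there is a nonzero $\mu\in M$ with $A_i(z)\mu=\prod_{s\in\Sigma_i}(z-u_s)\mu$
for all $i$. The generator $1\otimes1$ gives a weight, and $\fa\cap\Gamma$
vanishes at all weights. We reach a contradiction by showing that the weights
are Zariski dense.

Let $\mu$ have weight $u$, and let $s\in\Sigma_i$. By \eqref{AB}, the vector
$B_i(u_s)\mu$ is zero or has the weight obtained by raising $u_s$ to $u_s+d_i$.
By \eqref{CB}, it can be zero only if
$$
u_t-u_s=d_i+c_{ij}/2+kd_j\quad\text{for some }
j\ne i,\ t\in\Sigma_j,\ 0\le k<m_{ij}.
$$
Choose a $\QQ$-linear retraction $\operatorname{re}:\Bbbk\to\QQ$, and put
$\ell_s=\operatorname{re}(u_s)+d_s/2$. Since
$d_i+d_j+c_{ij}=\frac12(\cal_i+\cal_j,\cal_i+\cal_j)>0$, the displayed equality
implies $0<\ell_t-\ell_s\le\kappa$, for a constant $\kappa$ depending only on
$\bG$.

Number $\Sigma$ so that $\ell_1\ge\ell_2\ge\cdots$. Raise $u_1$ a total of $n_1$
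times, then $u_2$ a total of $n_2$ times, and so on. No obstruction occurs if
$n_sd_s>n_{s+1}d_{s+1}+\kappa$ for all $s<|\al|$. The weights so obtained are
dense.
\end{proof}

\section{The boundary}

\subsection{}\label{kato}
Let $\bar Z^\al$ be the closure of $Z^\al$ in
$\prod_{i\in I}\PP(V_i[z]_{\le a_i})$. It carries line bundles
$\CO(\check\lambda)$, where $\CO(\check\omega_i)$ comes from the $i$-th factor.
For $\al\le\al'$, multiplication of $\phi_i$ by $z^{a_i'-a_i}$ embeds
$\bar Z^\al$ into $\bar Z^{\al'}$. These are Richardson varieties in the
semi-infinite flag manifold, and we use the following result of Kato
\cite[Theorem~B and Corollary~C]{Ka}.

\smallskip
\emph{The variety $\bar Z^\al$ is normal. For $\al\le\al'$ and every dominant
$\check\lambda$, regular or not, the restriction
$H^0(\bar Z^{\al'},\CO(\check\lambda))\to H^0(\bar Z^\al,\CO(\check\lambda))$ is
surjective.}
\smallskip

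It is stated there for simple groups, and it passes at once to products.

On $\bar Z^\al$ the coefficient of $z^{a_i}$ in $\phi_i$ is $t_iv_i$, where
$t_i$ is a section of $\CO(\check\omega_i)$. The subset $Z^\al$ is given by
$\prod_{i\in I}t_i\ne0$. Let $\tilde Z^\al$ be given by
$\prod_{i\notin J}t_i\ne0$. It is projective over the space of based quasimaps
to $\bX_J$ of degree $\varpi_*\al$. Dilations of $z$ preserve $\tilde Z^\al$, so
its ring of regular functions $\CC[\tilde Z^\al]$ is a graded subalgebra of
$\CC[Z^\al]$.

We also use the stack $\CG^\al$ of genus zero stable maps to $\PP^1\times\bX$ of
degree $(1,\al)$ with one marked point, which is sent to $(\infty,\bB)$. By
\cite{FP} and homogeneity, it is smooth and proper, and $\CM^\al$ is the
complement of a divisor whose general points are curves with two components.
There is a morphism $\CG^\al\to\bar Z^\al$ extending the identity of $\CM^\al$
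\cite[Main Lemma]{Gi}. It keeps the horizontal component, and replaces a
vertical tree of degree $\gamma$ over a point of $\PP^1$ with the defect
$\gamma$ at this point.

\subsection{}
For $0\ne\gamma\in\BN[J]$ let $\Omega_\gamma\subset\bP_J/\bB$ be the set of
points joined to $\bB$ by a genus zero stable map of degree $\gamma$. It is a
curve neighborhood in the sense of \cite{BM}. Put $\Omega_0=\{\bB\}$.

Stable maps can be smoothed, so $\Omega_\gamma$ is the closure of
$\{\phi(0):\phi\in\CM^\gamma\}$. In particular it is irreducible. Since
$\phi(0)$ is invariant under dilations,
\begin{equation}\label{dim}
\dim\Omega_\gamma<2|\gamma|\qquad(\gamma\ne0).
\end{equation}
Attaching components shows that $\Omega_\gamma$ grows with $\gamma$. We have
$\Omega_{\al_j}=\bP_{\{j\}}/\bB$, and chains of such lines show that
$\Omega_\gamma=\bP_J/\bB$ for large $\gamma$.

For $p=(\al,D,g\bB)$ and $q=(\al',D',g'\bB)$ write $q\preceq p$ if
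$$
\al'\le\al,\qquad D_i\text{ divides }D_i'\text{ for all }i\notin J,\qquad
g'\bB\in g\,\Omega_{(\al-\al')_J}.
$$
Concatenation of curves shows that this relation is transitive.

\begin{lem}\label{closure}
$1)$ If $j\in J$ and $\langle\al,\cal_j\rangle>0$, then $\CM_p$ is covered by
the $\CM_q$ with $q=(\al-m\al_j,D,g'\bB)\preceq p$ and $m>0$.

$2)$ $Z_p$ is the union of the $\CM_q$ with $q\preceq p$. It suffices to take
special $q$.

$3)$ $Z$ is covered by the $\CM_q$ with $q$ special. For every large lift $\al$
of $\beta$ we have $Z=Z_{(\al,1,\bB)}$.
\end{lem}

\begin{proof}
1) A map $\phi\in\CM^\al$ is a section of the ruled surface
$\PP^1\times_{\bX_{\{j\}}}\bX$, with self-intersection
$\langle\al,\cal_j\rangle$. This surface has a section of nonpositive
self-intersection. Its degree is $\al-m\al_j$ with $m>0$, and its value at
$\infty$ lies in $\bP_{\{j\}}/\bB$.

2) Multiplication by $D$ is a closed embedding, so we may assume that $D=1$ and
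$g=1$. By properness, $Z_p$ is the image of the part of $\CG^\al$ lying over
$\tilde Z^\al$. A point of this part consists of a horizontal component $\phi'$
of some degree $\al'$, some trees over $\BA^1$, and a possibly empty tree over
$\infty$. The last tree has degree in $\BN[J]$ and joins $\bB$ to
$\phi'(\infty)$. The image of this point lies in $\CM_q$, where
$q=(\al',D',\phi'(\infty))\preceq p$ and $D'$ records the trees over $\BA^1$.
Conversely, every point of $\CM_q$ with $q\preceq p$ arises in this way. The
second assertion follows from 1) by induction on $|\al'|$.

3) Every map $\PP^1\to\bX_J$ lifts to $\bX$, since $\varpi$ is projective and
Zariski locally trivial. So the $\CM_q$ cover $Z$, and by 1) the special ones
do. If $\al$ is large, then $q\preceq(\al,1,\bB)$ for all special $q$.
\end{proof}

\subsection{}
We define $\deg_S$ for rational functions of $x,\eta$ as the degree in the
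variables $x_s,\eta_s$ with $s\in S$. Put $\Sigma_J=\bigsqcup_{j\in J}\Sigma_j$.

\begin{pr}\label{functions}
$1)$ The algebra $\CC[\tilde Z^\al]$ is generated by the coefficients of the
$\phi_i$, $i\notin J$. Thus $\iota_p^*$ identifies $\CC[Z_p]$ with
$\CC[\tilde Z^\al]$ for every $p\in\Lambda_\al$.

$2)$ Let $f$ be regular on $U\cup\CM^\al$, and let $\deg_Sf\le0$ for all
$S\subset\Sigma_J$. Then $f\in\CC[\tilde Z^\al]$.
\end{pr}

\begin{proof}
1) Let $f\in\CC[\tilde Z^\al]$ be homogeneous of degree $m$. Choose
$\al'\ge\al$ with all $a_i'$ large compared with $m$. For large $n$, the product
$f\prod_{i\notin J}t_i^n$ is a section of
$\CO(n\sum_{i\notin J}\check\omega_i)$ on $\bar Z^\al$. By Kato's theorem $f$
extends to some $f'\in\CC[\tilde Z^{\al'}]$. We may take $f'$ homogeneous of
degree $m$.

Write $\fn_-=\fr_-\oplus(\fn_-\cap\fp_J)$, where $\fr_-$ is the nilradical of
the opposite parabolic subalgebra. Any $\phi\in Z^{\al'}$ has a unique expansion
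at infinity
$$
\phi_i=z^{a_i'}(1+u_i)\exp(\xi)\exp(\xi')v_i\qquad(i\in I).
$$
Here $u_i,\xi,\xi'$ are power series in $z^{-1}$ without constant term, with
values in $\CC$, $\fr_-$ and $\fn_-\cap\fp_J$ respectively. The value $f'(\phi)$
depends only on their truncations at order $m$.

As $\al'$ is large, arbitrary such polynomials $u_i,\xi,\xi'$ of degree at most
$m$ in $z^{-1}$ define a point of $Z^{\al'}$. Varying $\xi'$ and the $u_j$,
$j\in J$, does not change the $\phi_i$ with $i\notin J$. So it moves the point
within a connected component of a projective fiber in $\tilde Z^{\al'}$, and it
does not change $f'$. Hence $f'$ is a polynomial in the coefficients of $\xi$
and of the $u_i$, $i\notin J$.

These coefficients are polynomials in those of the $\phi_i$, $i\notin J$.
Indeed, $1+u_i=z^{-a_i'}v_i^*(\phi_i)$, and
$\xi\mapsto(\exp(\xi)v_i)_{i\notin J}$ is a closed embedding of $\fr_-$.
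Restricting to $Z^\al$ proves the first assertion. The second follows because
the coefficients of $D_i\cdot g*\phi_i$ and of $\phi_i$ generate the same
algebra.

2) The quasimaps with defect of degree $\gamma$ form an irreducible subset of
$Z^\al$ of codimension $|\gamma|$, and it meets $U$. So the complement of
$U\cup\CM^\al$ in $Z^\al$ has codimension at least $2$. By normality it remains
to exclude poles along the prime divisors of $\tilde Z^\al-Z^\al$. Each of these
is the birational image of a boundary divisor $\Delta$ of $\CG^\al$.

At a general point of $\Delta$ there is one vertical component. It lies over
$\infty$, carries the marked point, and has degree $0\ne\gamma\in\BN[J]$. Give
it a coordinate $z'$ equal to $0$ at the node and to $\infty$ at the marked
point. Then this component is a general map $\phi''\in\CM^\gamma$, so that
$\phi''(0)=n\in\bN_-$. The horizontal component is $n\phi'$ with
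$\phi'\in\CM^{\al-\gamma}$ general.

Approach this point along a disc transversal to $\Delta$. On the nearby smooth
curves $z'=\epsilon z$, with $\epsilon\to0$. The $x_s$ and $\eta_s$ are the
finite poles and the residues of the forms $\chi_i\,dz$. Let
$S\subset\Sigma_J$ index the poles which tend to the vertical component. For
$s\in S$ the pairs $(\epsilon x_s,\epsilon\eta_s)$ tend to the coordinates of
$\phi''$. For $t\notin S$ the pairs $(x_t,\eta_t)$ tend to those of $\phi'$.

The limits of the $\epsilon x_s$ are distinct and nonzero, and the limits of the
$x_t$ are distinct. The denominator of $f$ is a product of differences of the
$x$'s. Therefore $f=O(\epsilon^{-\deg_Sf})$ stays bounded, and it has no pole
along $\Delta$.
\end{proof}

\subsection{}
For $a\in\cD$ let $\ord_s a$ be the least exponent of $Y_s$ occurring in $a$.
Let $\CV$ be the finite set of valuations of $\cD$ consisting of the $\ord_s$,
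$s\in\Sigma$, and the $-\deg_S$, $\emptyset\ne S\subset\Sigma_J$. Put
$$
\CB^\al=\{a\in\CA^\al:\ \nu(a)\ge0\text{ for all }\nu\in\CV\},
$$
and filter this algebra by degree. For a triple $p$, let $p^0$ be obtained by
replacing each $D_i$ with $z^{\deg D_i}$.

\begin{pr}\label{image}
We have $\gr\CB^\al=\CC[\tilde Z^\al]$. For $p\in\Lambda_\al$ the map $\rho_p$
induces an isomorphism of filtered algebras $\CF/K_p\cong\CB^\al$, and $\gr K_p$
is the kernel of $\CF\to\CC[Z_{p^0}]$.
\end{pr}

\begin{proof}
For $i\notin J$ the coefficients of $A_i$ lie in $\CB^\al$, and the $\partial_k$
do not decrease any $\nu\in\CV$. So $\rho_p$ is a filtered homomorphism to
$\CB^\al$. By \S\ref{degS}, $\gr\rho_p$ is the pull-back under $\iota_{p^0}$.
Its image is $\CC[\tilde Z^\al]$ by Proposition~\ref{functions}.1.

Now let $0\ne a\in\CB^\al$. Its symbol $\bar a$ is regular on $\CM^\al$ by
Proposition~\ref{regular}. It is regular on $U$ because $\ord_sa\ge0$ for all
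$s$. In passing to the symbol we discard some monomials of the numerators, and
replace the factors $x_s-x_t+c$ of the denominators by $x_s-x_t$. Hence
$\deg_S\bar a\le\deg_Sa\le0$ for $S\subset\Sigma_J$. By
Proposition~\ref{functions}.2, $\bar a\in\CC[\tilde Z^\al]$.

Thus the filtration of $\CB^\al$ is nonnegative and $\gr\rho_p$ is onto
$\gr\CB^\al$. The remaining assertions follow by induction on the degree.
\end{proof}

\subsection{}
To $p=(\al,D,g\bB)$ and $\nu\in\CV$ we attach an irreducible closed set
$T(p,\nu)$ of triples $q\preceq p$:
\begin{align*}
T(p,\ord_s)&=\{(\al-\al_i,D',g\bB):\ D\text{ divides }D'\}
&&(s\in\Sigma_i),\\
T(p,-\deg_S)&=\{(\al-\gamma,D,g'\bB):\ g'\bB\in g\,\Omega_\gamma\},
\end{align*}
where $\gamma$ is the colored cardinality of $S$. The first set is a point if
$i\in J$ and a line otherwise.

\begin{pr}\label{residue}
We have $\{a\in\CF:\nu(\rho_pa)>0\}=K_{T(p,\nu)}$. Consequently $q\preceq p$
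implies $K_p\subset K_q$.
\end{pr}

\begin{proof}
We compute the image of $\Phi_l^\al$, $l\notin J$, in the residue ring
$\{\nu\ge0\}/\{\nu>0\}$.

Let $\nu=\ord_s$ with $s\in\Sigma_i$. The residue ring contains
$\cD^{\al-\al_i}[x_s]$, with $x_s$ central. Each $e_k$ goes to $e_k$, and $A_l$
goes to $(z-x_s)^{\delta_{il}}A_l$. By \eqref{Phi}, $\Phi_l^\al$ goes to
$(z-x_s)^{\delta_{il}}\Phi_l^{\al-\al_i}$. Specializing $x_s$ in all possible
ways gives the assertion.

Let $\nu=-\deg_S$. View $x_s,\eta_s$, $s\in S$, as the coordinates of a generic
map $\phi\in\CM^\gamma$, and put $n=\phi(0)\in\bN_-\cap\bP_J$. Then
$\chi_k(n)=-\sum_{s\in S\cap\Sigma_k}\eta_s/x_s$. The derivation induced by
$\partial_k$ on $\gr_S\cD^\al$ is
$$
\bar\partial_k=\ad e_k'+\chi_k(n)\ad h_k'-\tau_k .
$$
Here $e_k',h_k'$ are the elements $e_k,h_k$ of $\cD^{\al-\gamma}$, and $\tau_k$
is the vector field on $\CM^\gamma$. Indeed, on $x_s,\eta_s$ with $s\in S$ this
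is Lemma~\ref{ham}. On $x_t$ with $t\notin S$ it is obvious. On $Y_t$ with
$t\notin S$ it holds because the class of $[Y_s,Y_t]$ in degree zero is
$c_{st}\eta_sx_s^{-1}Y_t$ for $s\in S$.

Put $\Phi'=\Phi_l^{\al-\gamma}$, and note that $\chi_k(n)=0$ for $k\notin J$.
From \eqref{Phi}, \eqref{hf} and \eqref{flow} we get
$$
\bar\partial_k(n\Phi')=-n\bigl(E_k+\chi_k(n)H_k\bigr)\Phi'-\tau_k(n)\Phi'
=-E_kn\Phi'.
$$
Moreover $v_l^*(n\Phi')=A_l$. The image of $\Phi_l^\al$ satisfies the same
equations, so it equals $n\Phi'$. As $n$ is the generic point of
$\Omega_\gamma$, the assertion follows.

In particular $K_p\subset K_q$ for $q\in T(p,\nu)$. Any $q\preceq p$ is reached
from $p$ by such steps. If $\gamma=(\al-\al')_J$ is nonzero, first use a set $S$
of this cardinality. Then add the roots of $D'/D$ one at a time.
\end{proof}

\subsection{}\label{proof1}
\emph{Proof of Theorem~\ref{quant}.}
For a lift $\al$ of $\beta$ write $K_\al=K_{(\al,1,\bB)}$. If $\al$ is large,
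then $\gr(\CF/K_\al)=\CC[Z]$ by Lemma~\ref{closure}.3 and
Proposition~\ref{image}. For large lifts $\al\le\al'$ we have
$K_{\al'}\subset K_\al$ by Proposition~\ref{residue}. These two ideals have the
same associated graded, so they coincide. Every triple is
$\preceq(\al',1,\bB)$ for some such $\al'$. Therefore $\bigcap_pK_p=K_\al$ and
$\CY\cong\CB^\al$.

The projection $\CM^\al\to\CM$ is dominant. It is Poisson for our bracket by
\S\ref{degS}, and for the bracket of \cite{FKMM} by \cite[Proposition~1]{FKMM}.
So the two brackets on $\CM$ agree. \qed

\section{Symplectic leaves}

\subsection{}
By a leaf of the possibly singular variety $Z$ we mean a class of points which
can be joined by chains of Hamiltonian trajectories. The first part of the next
theorem extends \cite[Theorem~2]{FKMM} to $Z$, by the same method.

\begin{thm}\label{leaves}
$1)$ The leaves of $Z$ are the sets $\CM_p$ with $p$ special. Two special
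triples $(\al,D,g\bB)$ and $(\al',D',g'\bB)$ give the same leaf if and only if
$\al=\al'$, $D=D'$ and $g^{-1}g'\in\bP_{J(\al)}$.

$2)$ The closure $Z_p$ of the leaf $\CM_p$ is normal of dimension $2|\al|$. It
is the union of the leaves $\CM_q$ with $q$ special and $q\preceq p$.
\end{thm}

\begin{proof}
A point of $\CM_p$ determines its defect $D$ and its underlying map
$\psi=\varpi\phi$, where $\phi$ has degree $\al$ and $\phi(\infty)=g\bB$. The
map $\psi$ defines a torsor under the Levi group $\bL_J$, and $\phi$ reduces
this torsor to the Borel subgroup. The line bundle attached to a root
$\check\theta$ of $\bL_J$ has degree $-\langle\al,\check\theta\rangle$.

Let $\al$ be special. Then this degree is zero for the roots of $\bL_{J(\al)}$,
and positive for the other positive roots. So the projection of $\phi$ to
$\bX_{J(\al)}$ is the Harder--Narasimhan flag. By its uniqueness, $\psi$
determines $\al$ and $g\bP_{J(\al)}$. Conversely, the pull-back of
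$\bX\to\bX_{J(\al)}$ to $\PP^1$ is trivial, and $\phi$ is a constant section.
The other constant sections have the same degree, so $\CM_p$ depends only on
$\al$, $D$ and $g\bP_{J(\al)}$. By Lemma~\ref{closure}.3 the distinct sets
$\CM_p$ with $p$ special form a partition of $Z$.

Treat the coefficients of $D$ as central variables with their natural degrees.
Then $\rho_p$ becomes a filtered homomorphism
$\CY\to\CB^\al\otimes\CC[\BA^{\beta-\varpi_*\al}]$. Passing to $\gr$ and
specializing $D$, we see that every $\iota_p$ is Poisson. For special $p$ it is
an immersion of a connected symplectic manifold
\cite[Corollary~1 and Lemma~5]{FKMM}. So $\CM_p$ is an open subset of a leaf.
Since these sets partition $Z$, they are the leaves.

Part 2) follows from Lemma~\ref{closure}.2, Proposition~\ref{functions}.1 and
the normality of $\tilde Z^\al$.
\end{proof}

\section{Primitive ideals}

\subsection{}
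From now on $K_p$ and $K_T$ denote the corresponding ideals of $\CY$. The
algebra $\CY$ is Noetherian and of countable dimension over $\CC$. So its simple
modules have only scalar endomorphisms, and each prime ideal is an intersection
of primitive ones \cite[\S9.1]{MR}.

Let $T\subset\Lambda_\al$ be closed. Let $T'\subset T$ be an affine open subset
over which $g\in\bP_J$ can be chosen regularly. The $\rho_q$, $q\in T'$, combine
into a homomorphism
\begin{equation}\label{family}
\CY\otimes\CC[T']\to\CB^\al\otimes\CC[T'].
\end{equation}
It is surjective, since we can divide by the monic $D_i$ and apply $g^{-1}$. If
$T'$ is dense in $T$, it embeds $\CY/K_T$ into $\CB^\al\otimes\CC[T']$.

\begin{lem}\label{step}
Let $p\in\Lambda_\al$.

$1)$ A prime ideal strictly containing $K_p$ contains some $K_{T(p,\nu)}$.

$2)$ If $p$ is not special, then $K_p=K_{T(p,\nu)}$ for some $\nu$.

$3)$ If $p$ is special, then $K_p$ is primitive.
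\end{lem}

\begin{proof}
1) Let $\fP$ be a nonzero prime ideal of $\CB^\al=\CY/K_p$. By
Proposition~\ref{simple} we can write $1=\sum u_kr_ku_k'$ with $r_k\in\fP$ and
$u_k,u_k'\in\CA^\al$. Let $\fc$ be the product, in any order, of the ideals
$\{a\in\CB^\al:\nu(a)>0\}$, $\nu\in\CV$. For large $n$, the sets $\fc^nu_k$ and
$u_k'\fc^n$ lie in $\CB^\al$ by the definition of this algebra. So
$\fc^{2n}\subset\fP$, and $\fP$ contains one of the factors of $\fc$. Now apply
Proposition~\ref{residue}.

2) Let $j\in J$ and $\langle\al,\cal_j\rangle>0$. Choose $s\in\Sigma_j$ and put
$T=T(p,-\deg_{\{s\}})$. By Lemma~\ref{closure}, the $Z_{q^0}$ with $q\in T$
cover $\CM_{p^0}$. By Proposition~\ref{image},
$$
\gr K_T\subset\bigcap_{q\in T}\gr K_q\subset\gr K_p.
$$
Since $K_p\subset K_T$, these two ideals are equal.

3) The Gelfand--Kirillov dimension of $\CY/K_p$ is $\dim Z_p=2|\al|$. If
$T=T(p,\nu)\subset\Lambda_{\al'}$, then that of $\CY/K_T$ is at most
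$2|\al'|+\dim T$. This is less than $2|\al|$, because $\dim T\le1$ for
$\nu=\ord_s$, and by \eqref{dim} otherwise. So all the $K_{T(p,\nu)}$ strictly
contain the prime ideal $K_p$, and so does their intersection. By 1), $K_p$ is
not an intersection of strictly larger primitive ideals. Hence it is primitive.
\end{proof}

\subsection{}
To iterate Lemma~\ref{step} we must pass from a family of ideals to one of its
members. In this subsection $\fP$ is a primitive ideal of $\CY$.

\begin{lem}\label{bimod}
Let $V$ be a finite dimensional vector space and $N\subset\CY\otimes V$ a
subbimodule. Suppose that $N\not\subset\fP\otimes V+\CY\otimes V'$ for every
proper subspace $V'$. Then $\fa\otimes V\subset N$ for some ideal
$\fa\not\subset\fP$.
\end{lem}

\begin{proof}
Put $\bar\CY=\CY/\fP$. Suppose that $a,b\in\bar\CY$, $a\ne0$, and $acb=bca$ for
all $c$. We claim that $b\in\CC a$. Take a vector $\mu$ in a faithful simple
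module with $a\mu\ne0$. If $a\mu$ and $b\mu$ were independent, the density
theorem would give $c$ with $cb\mu=\mu$ and $ca\mu=0$, which is absurd. So
$b\mu=\lambda a\mu$ for a scalar $\lambda$. Then $(b-\lambda a)ca\mu=0$ for all
$c$, and $b=\lambda a$.

Let $\bar N$ be the image of $N$ in $\bar\CY\otimes V$. Let $V'$ consist of
those $v$ for which $a\otimes v\in\bar N$ for some $a\ne0$. As $\bar\CY$ is
prime, $V'$ is a subspace, and $\fc\otimes V'\subset\bar N$ for a nonzero ideal
$\fc$. Suppose that $V'\ne V$. Then the image of $\bar N$ in
$\bar\CY\otimes V/V'$ is nonzero. Choose in it a nonzero tensor
$r=\sum a_k\otimes w_k$ with the least number of terms. The tensors
$a_1cr-rca_1$ are shorter, hence zero. By the claim, $r=a\otimes w$.
Multiplying by $\fc$ we find that a lift of $w$ lies in $V'$, a contradiction.
So $V'=V$.

Thus for a basis $(w_l)$ of $V$ there are $r_k=\sum_la_{kl}\otimes w_l\in N$
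such that $a_{kl}\in\fP$ exactly when $k\ne l$. For $k\ne l$ choose $c$ with
$a_{ll}ca_{kk}\notin\fP$, and replace $r_k$ by $a_{ll}cr_k-r_lca_{kl}$. This
keeps the stated property and makes the entry $(k,l)$ zero. Clearing the columns
one after another, we arrive at $a_k\otimes w_k\in N$ with $a_k\notin\fP$. Take
for $\fa$ the product of the ideals $\CY a_k\CY$.
\end{proof}

\begin{lem}\label{proper}
Let $T\subset\Lambda_\al$ be closed. If $\fP\supset K_T$, then $\fP\supset K_q$
for some $q\in T$.
\end{lem}

\begin{proof}
Suppose not. Complete $\BA^{\beta-\varpi_*\al}$ to a projective space, and let
$\bar T$ be the resulting projective closure of $T$. Let $\bigoplus\CS_n$ be its
homogeneous coordinate ring for some projective embedding. Let
$N_n\subset\CY\otimes\CS_n$ consist of the elements whose value at each $q\in T$
lies in $K_q$.

We claim that at every $q_0\in\bar T$ some element of some $N_n$ has a value
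outside $\fP$. It suffices to find a $\CY$-valued regular function with these
properties on a neighborhood of $q_0$. One then multiplies it by a high power of
a form which is nonzero at $q_0$ and vanishes off this neighborhood.

Let $q_0\in T$. The map \eqref{family} is a surjection onto a free
$\CC[T']$-module, so its kernel specializes onto $K_{q_0}$. By assumption
$K_{q_0}\not\subset\fP$.

Let $q_0\notin T$. Then some coefficient $\delta$ of some $D_i$ is such that
$1/\delta$ is regular and zero at $q_0$. The coefficients of the monic polynomial
$v_i^*(\Psi_i)$ commute in $\CY$, by the embedding of Theorem~\ref{quant}. Modulo
$K_q$ this polynomial is divisible by the polynomial $D_i$ of $q$. The
coefficients of a monic factor satisfy universal integral equations over the
coefficients of the product. So there are $u_k\in\CY$ with
$$
\delta(q)^n+u_1\delta(q)^{n-1}+\dots+u_n\in K_q\qquad(q\in T).
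$$
The function $1+u_1/\delta+\dots+u_n/\delta^n$ has value $1$ at $q_0$. This
proves the claim.

Let $\CI_n\subset\CS_n$ be the least subspace with
$N_n\subset\fP\otimes\CS_n+\CY\otimes\CI_n$. Then $\bigoplus\CI_n$ is an ideal,
and by the claim it has no zeros on $\bar T$. So $\CI_n=\CS_n$ for large $n$. By
Lemma~\ref{bimod}, $\fa\otimes\CS_n\subset N_n$ for some $\fa\not\subset\fP$.
But then $\fa\subset K_T\subset\fP$, a contradiction.
\end{proof}

\subsection{}
We give the set of leaves the quotient of the Zariski topology of $Z$, and
$\Prim\CY$ the Jacobson topology.

\begin{thm}\label{prim}
The assignment $\CM_p\mapsto K_p$, for special $p$, is a $\bP_J$-equivariant
homeomorphism from the space of symplectic leaves of $Z$ onto $\Prim\CY$. The
Poisson algebra $\gr(\CY/K_p)$ is isomorphic to the algebra of functions on the
closure of the leaf $\CM_p$. Every prime ideal of $\CY$ is completely prime.
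\end{thm}

\begin{proof}
The map is well defined by Theorem~\ref{leaves}, Lemma~\ref{stab} and
Lemma~\ref{step}.3. It is clearly equivariant. Both $\gr(\CY/K_p)$ and
$\CC[Z_p]$ are isomorphic to the Poisson algebra $\CC[\tilde Z^\al]$, by
Propositions~\ref{functions} and~\ref{image}.

For any triple $p$ we claim that
\begin{equation}\label{over}
\{\fP\in\Prim\CY:\fP\supset K_p\}=\{K_q:\ q\preceq p,\ q\text{ special}\}.
\end{equation}
The right side is contained in the left by Proposition~\ref{residue}. Let
$\fP\supset K_p$ be primitive. If $p$ is special and $\fP=K_p$, there is nothing
to prove. Otherwise $\fP$ contains some $K_{T(p,\nu)}$ by Lemma~\ref{step}. By
Lemma~\ref{proper} it contains $K_q$ for some $q\in T(p,\nu)$. Induction on
$|\al|$ proves \eqref{over}. Since $K_p=0$ for a suitable $p$, our map is
surjective.

Suppose that $K_p=K_q$ for special $p=(\al,D,g\bB)$ and $q=(\al',D',g'\bB)$. The
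remainder of $\Psi_i$ modulo $D'_i$ has coefficients in $K_q$. Applying
$\rho_p$, we see that $D_i'$ divides $D_iA_i$ in $\Gamma[z]$, and so it divides
$D_i$. By symmetry $D=D'$. By Proposition~\ref{image}, $Z_{p^0}=Z_{q^0}$, and
hence $Z_p=Z_q$. The dense constructible subsets $\CM_p$ and $\CM_q$ of this
variety meet, so they are the same leaf. Thus our map is injective.

For a closed $T\subset\Lambda_\al$ let $\langle T\rangle$ be the set of leaves
$\CM_q$ with $q$ special and $q\preceq p$ for some $p\in T$. By \eqref{over} and
Lemma~\ref{proper}, it corresponds to the set of primitive ideals containing
$K_T$. By Lemma~\ref{closure}.2, the union of these leaves is
$\bigcup_{p\in T}Z_p$. This union is closed. Indeed, the incidence variety
$\{(p,\phi):p\in T,\ \phi\in Z_p\}$ is closed in $T\times Z$. It is proper over
$Z$, because $\bP_J/\bB$ is projective and $D_i$ is a monic factor of
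$v_i^*(\phi_i)$. So $\langle T\rangle$ is closed in both topologies. For special
$p$, the set $\langle\{p\}\rangle$ is the closure of the point $\CM_p$ in both.

Conversely, take a set of leaves which is closed in one of the two topologies.
For special $\al$, let $T_\al$ consist of those $p\in\Lambda_\al$ for which
$\CM_p$ belongs to this set. Then $T_\al$ is closed, because $\iota_p$ and
$\rho_p$ depend regularly on $D$ and $g$. Our set is the finite union of the
$\langle T_\al\rangle$. Hence the two topologies agree.

Finally, a prime ideal is the intersection of the primitive ideals containing
it. So it is a finite intersection of ideals $K_T$ with $T$ closed and
irreducible, and it equals one of them. The algebra $\CY/K_T$ embeds into
$\CB^\al\otimes\CC[T']$, which is a domain because its associated graded algebra
is one.
\end{proof}

\begin{thebibliography}{KWWY}

\bibitem[BDF]{BDF} A.~Braverman, G.~Dobrovolska, M.~Finkelberg,
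\emph{Gaiotto--Witten superpotential and Whittaker D-modules on monopoles},
Adv. Math. {\bf 300} (2016), 451--472.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima,
\emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices
in the affine Grassmannian}, Adv. Theor. Math. Phys. {\bf 23} (2019), 75--166.

\bibitem[BM]{BM} A.~Buch, L.~Mihalcea, \emph{Curve neighborhoods of Schubert
varieties}, J. Differential Geom. {\bf 99} (2015), 255--283.

\bibitem[FO]{FO} B.~Feigin, A.~Odesskii, \emph{Vector bundles on an elliptic
curve and Sklyanin algebras}, Amer. Math. Soc. Transl. (2) {\bf 185} (1998),
65--84.

\bibitem[FKMM]{FKMM} M.~Finkelberg, A.~Kuznetsov, N.~Markarian, I.~Mirkovi\'c,
\emph{A note on a symplectic structure on the space of $G$-monopoles},
Comm. Math. Phys. {\bf 201} (1999), 411--421; corrected version
arXiv:math/9803124.

\bibitem[FM]{FM} M.~Finkelberg, I.~Mirkovi\'c, \emph{Semi-infinite flags. I},
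Amer. Math. Soc. Transl. (2) {\bf 194} (1999), 81--112.

\bibitem[FR1]{FR1} M.~Finkelberg, L.~Rybnikov, \emph{Quantization of Drinfeld
Zastava in type A}, J. Eur. Math. Soc. {\bf 16} (2014), 235--271.

\bibitem[FR2]{FR2} M.~Finkelberg, L.~Rybnikov, \emph{Quantization of Drinfeld
Zastava in type C}, arXiv:1306.5427.

\bibitem[FP]{FP} W.~Fulton, R.~Pandharipande, \emph{Notes on stable maps and
quantum cohomology}, Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997), 45--96.

\bibitem[FuO]{FuO} V.~Futorny, S.~Ovsienko, \emph{Galois orders in skew monoid
rings}, J. Algebra {\bf 324} (2010), 598--630.

\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev, S.~Oblezin,
\emph{On a class of representations of the Yangian and moduli space of
monopoles}, Comm. Math. Phys. {\bf 260} (2005), 511--525.

\bibitem[Gi]{Gi} A.~Givental, \emph{Equivariant Gromov--Witten invariants},
Internat. Math. Res. Notices (1996), 613--663.

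\bibitem[Go]{Go} K.~Goodearl, \emph{Semiclassical limits of quantized coordinate
rings}, in: Advances in Ring Theory, Birkh\"auser, 2010, 165--204.

\bibitem[KWWY]{KWWY} J.~Kamnitzer, B.~Webster, A.~Weekes, O.~Yacobi,
\emph{Yangians and quantizations of slices in the affine Grassmannian},
Algebra Number Theory {\bf 8} (2014), 857--893.

\bibitem[Ka]{Ka} S.~Kato, \emph{Frobenius splitting of Schubert varieties of
semi-infinite flag manifolds}, Forum Math. Pi {\bf 9} (2021), e5;
arXiv:1810.07106.

\bibitem[Ma]{Ma} O.~Mathieu, \emph{Bicontinuity of the Dixmier map},
J. Amer. Math. Soc. {\bf 4} (1991), 837--863.

\bibitem[MR]{MR} J.~McConnell, J.~Robson, \emph{Noncommutative Noetherian
rings}, Grad. Stud. Math. {\bf 30}, Amer. Math. Soc., 2001.

\bibitem[MW]{MW} D.~Muthiah, A.~Weekes, \emph{Coulomb branches, quantized
zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.

\bibitem[NW]{NW} H.~Nakajima, A.~Weekes, \emph{Coulomb branches of quiver gauge
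theories with symmetrizers}, J. Eur. Math. Soc. {\bf 25} (2023), 203--230.

\bibitem[Ne]{Ne} A.~Negu\c t, \emph{The shuffle algebra revisited},
Int. Math. Res. Not. (2014), 6242--6275.

\end{thebibliography}

\end{document}
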